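\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remarks}{Remarks}[section]
\newtheorem{example}{Example}[section]

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title[Density of stability zones in Novikov's problem]{Density of stability zones in Novikov's problem with any number of quasiperiods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
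We consider level lines of quasiperiodic functions on the plane, that is, of restrictions of a smooth function on the $N$-torus to the planes of a given direction. We show for every $N\geq 4$ that, for an open and dense set of pairs consisting of a function and a direction, all the level lines lie in parallel straight strips of bounded width, and that this persists under perturbations. This was known for $N\leq 4$, and for $N\geq 5$ it answers a question of Dynnikov, Maltsev and Novikov. The main tool is the curve shortening flow applied to all the level lines in all the planes at once. It is an order-preserving semiflow on functions on the torus, with the mean length as a Lyapunov function.
\end{abstract}

\maketitle

\section{Introduction.}

Our motivation is the geometry of transport in two-dimensional media which are ordered but not periodic. Electrons of a metal in a strong magnetic field, charged particles drifting in quasicrystalline or two-layer potentials, and cold atoms in optical lattices all move along, or are confined by, level lines of a quasiperiodic function (see \cite{DeLeo,DMN} for surveys).

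A function on the plane is quasiperiodic with $N$ quasiperiods if it has the form
\begin{equation}\label{r:f}
f_z(x)=F(z+Ax),\qquad x\in\R^2,
\end{equation}
where $F$ is a function on $\T^N=\R^N/\Z^N$ and $A:\R^2\to\R^N$ is linear and injective. Its \emph{level lines} are the connected components of its level sets. Novikov's problem \cite{Nov82} is to describe the unbounded ones. Such a line is \emph{topologically regular} if it lies in a straight strip of finite width and passes through it. It may also be \emph{chaotic} and wander over the plane, as level lines of random potentials do. The regions of the parameter space where the regular behaviour is stable are called \emph{stability zones}. Each zone carries an integer vector, which determines the direction of the strips.

For $N=3$, the work of Zorich \cite{Zorich} and Dynnikov \cite{Dyn99} shows that the stability zones of a generic $F$ are dense in the space of directions. For $N=4$ this was proved by Dynnikov and Novikov \cite{DN}, following the approach proposed in \cite{Nov99}. Much less is known for $N\geq 5$. The levels at which unbounded lines occur form an interval \cite{DMN,Mal23}, which reduces to a point for potentials with dihedral symmetry \cite{Mal25}. As $N$ grows, quasiperiodic functions increasingly resemble random ones, and whether the stability zones are still dense for $N>4$ is listed as an open question by Dynnikov, Maltsev and Novikov \cite[Section 1]{DMN}.

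We show that they are dense for every $N$. As in \cite{Zorich,Nov99,DN}, we look for the zones near directions which satisfy integer relations. However, we do not study the topology of the level hypersurfaces of $F$. Instead, we let all the level lines move by curvature. The function then converges to a limit whose level sets in each plane consist of parallel straight lines. The limit depends monotonically on $F$ and inherits its translational symmetries, which allows us to compare nearby directions with different arithmetic properties.

We use the level set theory of \cite{ES,CGG,GGIS} and the theorem of Gage, Hamilton and Grayson \cite{GH,Gr}. To prove convergence, we average the energy against a translation-invariant measure to get a Lyapunov function, as is done for infinite chains in \cite{Sl00} and \cite{RS}, and argue as usual for contraction semigroups \cite{DS}. Density of the zones is then deduced from three propositions, which are stated in Section \ref{s:outline} and proved in Sections \ref{s:zones}--\ref{s:period}.

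\section{Statement of the results}\label{s:results}

Let $G_{N,2}$ be the Grassmannian of two-dimensional subspaces of $\R^N$. We identify functions on $\T^N$ with periodic functions on $\R^N$. The letter $m$ always denotes a primitive vector in $\Z^N$.

\begin{definition}\label{d:zone}
A pair $(F,\Pi)\in C(\T^N)\times G_{N,2}$ is \emph{regular of class} $m$ if $m\not\perp\Pi$, and there are constants $h^-<h^+$ and $W>0$ with the following property. In every plane parallel to $\Pi$, the function $z\mapsto m\cdot z$ varies by at most $W$ on each connected subset of $\{F\leq h^+\}$ and on each connected subset of $\{F\geq h^-\}$.

The \emph{stability zone} $\mathcal Z_m$ is the set of pairs which have a neighbourhood in $C(\T^N)\times G_{N,2}$ on which this holds with the same constants.
\end{definition}

Every level $h$ satisfies $h\leq h^+$ or $h\geq h^-$. Thus for a pair in $\mathcal Z_m$, all the level lines, singular or not, at all the levels and in all the planes, lie in strips of bounded width and of direction $\Pi\cap m^\perp$. The main result is the following.

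\begin{theorem}\label{t:main}
For every $N\geq4$, the pairs which belong to a stability zone form an open and dense subset of $C^\infty(\T^N)\times G_{N,2}$.
\end{theorem}

From it we deduce the behaviour of a generic function, and of a generic family.

\begin{corollary}\label{c:main}
Let $N\geq 4$.

(i) For a residual set of $F\in C^\infty(\T^N)$, the directions $\Pi$ for which $(F,\Pi)$ is in a stability zone form an open and dense subset of $G_{N,2}$.

(ii) Let $\Lambda$ be a compact manifold. For a residual set of smooth families $(F_\lambda,\Pi_\lambda)_{\lambda\in\Lambda}$, the parameters for which $(F_\lambda,\Pi_\lambda)$ is in a stability zone form an open and dense subset of $\Lambda$.

(iii) Let $(F,\Pi)\in\mathcal Z_m$ with $F$ smooth. In every plane parallel to $\Pi$, every level $h\in[h^-,h^+]$ which is non-singular in that plane contains a topologically regular line. The non-singular unbounded level lines which are not topologically regular cover a set of measure zero in $\T^N$.
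\end{corollary}

\begin{example}
If $F$ differs from $\cos (2\pi m\cdot z)$ by less than $1$ in the uniform norm, then $(F,\Pi)\in\mathcal Z_m$ for all $\Pi\not\perp m$. On the other hand, let $F=\cos2\pi z_1+\cos2\pi z_2$. If $\Pi$ projects isomorphically to the first two coordinates, the zero level in each plane is a connected net, so $(F,\Pi)$ is in no zone. Thus Corollary \ref{c:main}, (i) does not hold for every $F$.
\end{example}

\begin{remarks}
(i) As the zones are open in the uniform topology, Theorem \ref{t:main} also holds with $C^r$, $r\geq0$, in place of $C^\infty$.

(ii) For $N=4$ the theorem follows from \cite{DN}, where the set of functions in Corollary \ref{c:main}, (i) is even open and dense. The new cases are $N\geq5$.
\end{remarks}

\section{Outline of the paper}\label{s:outline}

We now fix the notation and state the three steps of the proof.

Let $\mathcal M$ be the set of injective linear maps $A:\R^2\to\R^N$, and let $\Pi_A$ be the image of $A$. The sets $z+\Pi_A\subset\T^N$ are the \emph{leaves} of $A$. We write $nA$ for the linear form $x\mapsto n\cdot Ax$, and set
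\[
R(A)=\{n\in\Q^N: nA=0\},\qquad R(v)=\{n\in\Q^N:n\cdot v=0\}\quad (v\in\R^N).
\]
By Kronecker's theorem, the closures of $\Pi_A$ and of $\R v$ in $\T^N$ are the subtori with the tangent spaces $R(A)^\perp$ and $R(v)^\perp$. The connected sets $\T_{m,s}=\{z\in\T^N:m\cdot z=s\}$, $s\in\R/\Z$, are the \emph{fibres} of $m$. We denote the uniform norm by $\|\cdot\|$, and the difference between the maximum and the minimum of a function by $\osc$.

We use the following standard fact of plane topology, and refer to it as \emph{duality}. If a compact subset of a rectangle contains no connected set which meets two given opposite sides, then its complement contains a path joining the other two sides. Similarly, if a compact subset of an annulus contains no connected set which meets both boundary circles, then its complement contains a non-contractible loop.

Let $S_t$ be the semigroup of viscosity solutions of the equation
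\begin{equation}\label{r:flow}
\partial_tu=|Du|\dv\left(Du/|Du|\right)
\end{equation}
on $\R^2$. For $F\in C(\T^N)$ and $f_z$ as in (\ref{r:f}), we define
\[
(S^A_tF)(z)=(S_tf_z)(0).
\]
We prove in Section \ref{s:flow} that $S_t^AF$ converges uniformly as $t\to\infty$, and that the limit $P_AF$ is on each leaf a function of one linear variable. Let
\begin{equation}\label{d:Delta}
\Delta_m(F,A)=\max_s\min_{\T_{m,s}}P_AF-\min_s\max_{\T_{m,s}}P_AF .
\end{equation}
In Section \ref{s:zones} we show that this quantity detects the stability zones.

\begin{proposition}\label{p:first}
The function $\Delta_m$ is lower semi-continuous on $C(\T^N)\times\mathcal M$. If $\Delta_m(F,A)>0$ and $mA\neq0$, then $(F,\Pi_A)\in\mathcal Z_m$.
\end{proposition}

We say that $A$ is \emph{cylindrical} if $R(A)=0$ and $\Pi_A$ contains a non-zero integer vector. Its leaves are then dense cylinders. These directions are among those called partially irrational in \cite{DMN,Mal23}. In Section \ref{s:resonant} we study the directions with $R(A)\neq0$, and obtain the following.

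\begin{proposition}\label{p:second}
Let $N\geq4$, and assume that $\Delta_m\leq0$ for all $m$ on a non-empty open subset of $C^\infty(\T^N)\times\mathcal M$. Then there is a cylindrical $A$ such that $P_AF$ is constant for all $F$ in a non-empty open subset of $C^\infty(\T^N)$.
\end{proposition}

In Section \ref{s:period} we show that this cannot happen.

\begin{proposition}\label{p:third}
Let $N\geq4$ and let $A$ be cylindrical. Then the functions $F$ for which $P_AF$ is not constant are dense in $C^\infty(\T^N)$.
\end{proposition}

These statements imply Theorem \ref{t:main}. Indeed, the zones are open by definition. By Propositions \ref{p:second} and \ref{p:third}, every non-empty open subset of $C^\infty(\T^N)\times\mathcal M$ contains a pair with $\Delta_m(F,A)>0$ for some $m$. By semi-continuity we can perturb $A$ so that in addition $mA\neq0$, and then $(F,\Pi_A)\in\mathcal Z_m$. Corollary \ref{c:main} is proved in Section \ref{s:last}.

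\section{Convergence of the flow}\label{s:flow}

In this and the next section $N\geq2$ is arbitrary. For bounded, uniformly continuous initial data $f$, the equation (\ref{r:flow}) has a unique bounded continuous viscosity solution $S_tf$. We need the following known properties \cite{ES,CGG,GGIS,Giga}; for (S4) see also \cite{GH,Gr}, and for (S5) see also \cite{EH}.

\begin{itemize}
\item[(S1)] $S_t$ preserves order, and commutes with translations and with $f\mapsto\theta\circ f$ for continuous monotone $\theta$. In particular, $\|S_tf-S_tg\|\leq\|f-g\|$.
\item[(S2)] Functions of one linear variable are fixed by $S_t$.
\item[(S3)] If $f_j\to f$ locally uniformly, with a common bound and modulus of continuity, then $S_tf_j\to S_tf$ locally uniformly.
\item[(S4)] A smooth Jordan domain $D$ of area larger than $2\pi t$ evolves by curve shortening into a Jordan domain $D(t)$, contained in the convex hull of $D$. This evolution preserves inclusion. If $\overline D\subset\{f<h\}$, then $D(t)\subset\{S_tf<h\}$.
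\item[(S5)] Let $f$ and all its derivatives be bounded. The equation
\[
\partial_tu=\omega\dv(Du/\omega),\qquad \omega=(|Du|^2+\ve^2)^{1/2},\qquad u(0)=f,
\]
has a unique bounded solution whose derivatives of all orders are bounded on bounded time intervals. Its solution operator is a contraction in the uniform norm, $\|Du\|\leq\|Df\|$, and $u(t)\to S_tf$ locally uniformly as $\ve\to0$.
\end{itemize}

By (S1), $(S_t^AF)(z+Ax)=(S_tf_z)(x)$. Hence $S^A_t$ is an order-preserving semigroup of contractions which acts on each leaf separately. It commutes with all the translations of $\T^N$, so $S_t^AF$ has the modulus of continuity of $F$. By (S3), the map $(F,A)\mapsto S^A_tF\in C(\T^N)$ is continuous for each $t$.

\begin{theorem}\label{t:limit}
For all $F\in C(\T^N)$ and $A\in\mathcal M$, the functions $S_t^AF$ converge uniformly as $t\to\infty$ to a function $P_AF$. For each leaf there is a non-zero $v\in\Pi_A$ such that, on the closure of that leaf, $P_AF$ is constant along the lines of direction $v$.
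\end{theorem}

We first describe the equilibria.

\begin{lemma}\label{l:equilibria}
A bounded continuous stationary viscosity solution $u$ of (\ref{r:flow}) on $\R^2$ is a function of one linear variable.
\end{lemma}

\begin{proof}
Let $\phi$ be smooth with a positive definite Hessian. We claim that the restriction of $\phi$ to $K=\{u\geq h\}$ has no local maximum at a point $p$ with $D\phi(p)\ne0$. The indicator function of $K$ is a decreasing limit of solutions $\theta_j\circ u$, thus a subsolution. At such a point it would be touched from above by $1+\phi(p)-\phi$, whose second derivative in the direction orthogonal to $D\phi(p)$ is negative. This contradicts the subsolution inequality. The same holds for $\{u\leq h\}$.

Let $\Omega$ be a component of $\{u>h\}$. If two sides of a triangle lie in $\Omega$, then so does the triangle. Indeed, enlarge the triangle by slightly prolonging these two sides within $\Omega$, and let $\ell$ be the height above its third side. If $\{u\leq h\}$ met the original triangle, then for small $\ve>0$ the maximum of $\ell+\ve|x|^2$ over the part of $\{u\leq h\}$ in the larger triangle would be attained at an interior point, contrary to the claim. As $\Omega$ is polygonally connected, it is convex.

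If $\Omega$ contained no line, there would be a linear $\ell$ with $|D\ell|\geq2$ and $\ell\leq C-2|x|$ on $\Omega$. Then $\ell+(1+|x|^2)^{1/2}$ would attain its maximum on the closed set $\Omega\cap\{u\geq h'\}$, which is non-empty for $h'>h$ close to $h$. This again contradicts the claim. Thus $\Omega$ is a union of parallel lines, and so is each component of $\{u<h\}$.

Assume $u$ is not constant, and fix $\inf u<h_0<\sup u$. The components of $\{u>h\}$, $h\geq h_0$, are disjoint from those of $\{u<h'\}$, $h'\leq h_0$. Hence all of them have the same direction, and $u$ is constant in that direction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Let $F$ be smooth, and let $L$ be a bound on $|Df_z|$. The solutions in (S5) with the initial data $f_z$ have the form $U(t,z+Ax)$. The function $U(t,\cdot)$ is continuous on $\T^N$ by the contraction property, and by interpolation so are its derivatives along the leaves. As the Haar measure is translation-invariant, we can integrate by parts along the leaves, and get
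\[
\frac{d}{dt}\int_{\T^N}\omega=\int_{\T^N}\frac{DU\cdot D\partial_tU}{\omega}=-\int_{\T^N}\frac{(\partial_tU)^2}{\omega}.
\]
Since $\omega^2\leq L^2+\ve^2$, we have $\int_0^\infty\int_{\T^N}(\partial_tU)^2\leq L^2+\ve^2$. Applying the Cauchy-Schwarz inequality and letting $\ve\to0$, we obtain for each $\tau>0$
\[
\sum_{j\geq0}\int_{\T^N}\left(S^A_{(j+1)\tau}F-S^A_{j\tau}F\right)^2\leq\tau L^2 .
\]
The orbit of $F$ is equicontinuous, and $\|S^A_{t+\tau}F-S^A_tF\|$ is non-increasing in $t$, so this norm tends to zero. Thus the orbit has a limit point which is fixed by the semigroup. The distance to a fixed point is non-increasing, so the whole orbit converges to it. By the contraction property, convergence extends to all continuous $F$. The last claim follows from Lemma \ref{l:equilibria} and continuity of $P_AF$.
\end{proof}

The operator $P_A$ is again an order-preserving contraction which acts on each leaf separately. In particular, if $F$ is invariant under a translation on a union of leaves preserved by that translation, then so is $P_AF$. Also, for continuous $\psi$ on $\R/\Z$,
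\begin{equation}\label{r:add}
P_A\big(F+\psi(m\cdot z)\big)=P_AF+\psi(m\cdot z)\qquad\text{if }mA=0.
\end{equation}
In place of continuity of $P_A$ in $A$, we have the following.

\begin{lemma}\label{l:near}
Let $G=P_{A_0}F$. Then $\|P_AF-P_AG\|\to0$ as $A\to A_0$.
\end{lemma}

\begin{proof}
As $P_AF=P_AS^A_tF$, the norm is at most $\|S_t^AF-S_t^{A_0}F\|+\|S_t^{A_0}F-G\|$. We first choose $t$ large, and then $A$ close to $A_0$.
\end{proof}

\section{The stability zones}\label{s:zones}

We now prove Proposition \ref{p:first}. The point is that curve shortening cannot cut a long connected set, nor retract it far in a bounded time.

\begin{lemma}\label{l:crossing}
Let $\delta,\rho>0$, and assume that $|f(x)-f(y)|<\delta$ whenever $|x-y|\leq2\rho$. If $S_tf\geq h+\delta$ on a straight line $\ell$, then no connected subset of $\{f\leq h\}$ reaches a distance larger than $r=\rho+\pi t/\rho$ from $\ell$ on both sides of $\ell$.
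\end{lemma}

\begin{proof}
Otherwise the open $\rho$-neighbourhood of such a set contains a path $\gamma$ with the same property. The open $\rho$-neighbourhood $\Omega$ of $\gamma$ lies in $\{f<h+\delta\}$. On each side of $\ell$, the path has a subpath which stays at a distance at least $\rho$ from $\ell$, and runs from the distance $\rho$ to a distance larger than $r$. The open $\rho$-neighbourhood of this subpath is connected, misses $\ell$, and has area larger than $2\rho(r-\rho)=2\pi t$.

A bounded connected open set compactly contains smooth Jordan domains of nearly full area: take finitely many disjoint closed discs, and join them by thin channels along a tree. We thus find smooth Jordan domains $D_+,D_-$ of area larger than $2\pi t$, compactly contained in $\Omega$ and lying on opposite sides of $\ell$. Joining them by one more channel, we find a smooth Jordan domain $D$ with $\overline{D}_\pm\subset D$ and $\overline D\subset\Omega$. By (S4), the connected set $D(t)$ contains $D_+(t)$ and $D_-(t)$, so it meets $\ell$. But $S_tf<h+\delta$ on $D(t)$, a contradiction.
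\end{proof}

\begin{proof}[Proof of Proposition \ref{p:first}]
The minimum of a continuous function over $\T_{m,s}$ is a continuous function $a(s)$, and $a(m\cdot z)$ is fixed by $S_t^A$ because of (S2). By comparison, $\min_{\T_{m,s}}S_t^AF$ is non-decreasing in $t$. Similarly, the maximum is non-increasing. Thus $\Delta_m$ is the supremum over $t$ of the continuous functions obtained by writing $S^A_t$ for $P_A$ in (\ref{d:Delta}), and so it is lower semi-continuous.

If $\Delta_m(F,A)>0$, there are $t$, $s^\pm$, $h^-<h^+$ and $\delta>0$ such that
\[
S_t^AF>h^++\delta\ \text{ on }\T_{m,s^+},\qquad S_t^AF<h^--\delta\ \text{ on }\T_{m,s^-}.
\]
These inequalities persist in a neighbourhood of $(F,A)$, in which we can also use the same $\rho$ in Lemma \ref{l:crossing}. If $mA\neq0$, then in each plane parallel to $\Pi_A$ the sets $\{m\cdot z\in s^\pm+\Z\}$ are families of parallel lines. Applying Lemma \ref{l:crossing} to $f_z$ and to $-f_z$, we obtain the property in Definition \ref{d:zone} with any $W>1+2r|mA|$. It remains to note that the map $A\mapsto\Pi_A$ is open.
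\end{proof}

If $P_AF$ is constant, Lemma \ref{l:crossing} applies for large $t$ to every straight line, which gives the following.

\begin{lemma}\label{l:bounded}
If $P_AF\equiv c$, then for all $z$ and $\delta>0$ the connected subsets of $\{f_z\leq c-\delta\}$ and of $\{f_z\geq c+\delta\}$ are bounded.
\end{lemma}

\section{Resonant directions}\label{s:resonant}

In this section we prove Proposition \ref{p:second}. We first show that, in the absence of zones, each resonance $mA=0$ determines a rational plane $M(m)$ containing $m$. We then show that these planes meet pairwise, and so have a common line. Finally, we choose a cylindrical direction whose period is not orthogonal to that line.

Shrinking the open set, we assume that $\Delta_m\leq0$ for all $m$ on $(\cV+\mathcal W)\times\cA$. Here $\cV$ is a non-empty convex open subset of $C^\infty(\T^N)$, $\mathcal W$ is a neighbourhood of zero, and $\cA\subset\mathcal M$ is an open ball with the centre $A_*$. Let $\cA_m=\{A\in\cA:mA=0\}$.

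We call a continuous function on a coset of a subtorus $H$ \emph{laminar} if it is not constant, and is invariant under a subtorus $H'\subset H$ of codimension one.

\begin{lemma}\label{l:laminar}
Let $g$ be laminar, and let $g'$ be a function on the same coset with $\|g-g'\|<\frac12\osc g$. If $g'$ is constant along some line of direction $v$, then $v$ is tangent to $H'$. In particular, $H'$ is determined by $g$, and is locally constant on the set of laminar functions.
\end{lemma}

\begin{proof}
A line which is not parallel to $H'$ meets every coset of $H'$ in the given coset of $H$. Hence $g$ takes all its values on that line.
\end{proof}

We call $A$ \emph{simple} if $\dim R(v)\leq\dim R(A)+1$ for all non-zero $v\in\Pi_A$. By Theorem \ref{t:limit} and Kronecker's theorem, if $A$ is simple, then $P_AF$ is constant or laminar on the closure of each leaf.

Let $R\subset\Q^N$ be a subspace of dimension at most $N-2$. Almost every $A$ with $\Pi_A\perp R$ is simple and has $R(A)=R$. Indeed, if $n_1,n_2\in\Q^N$ are independent modulo $R$, then $n_1A$ and $n_2A$ are independent for all such $A$ outside of a proper algebraic subset. We say that $A$ is \emph{generic in} $\cA_m$ if it is simple and $R(A)=\Q m$. The closures of its leaves are then the fibres of $m$.

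\begin{lemma}\label{l:osc}
For each $m$ there is $\kappa=\kappa(m)>0$ such that for all $F\in\cV$, $A\in\cA_m$ and all $s,s'$,
\begin{equation}\label{r:osc}
\osc_{\T_{m,s}}P_AF+\osc_{\T_{m,s'}}P_AF\geq4\kappa\,|\sin\pi(s-s')| .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\kappa$ so that $\psi(m\cdot z)\in\mathcal W$ for all the translates $\psi$ of $\kappa\sin2\pi s$. Let $a(s)$ and $b(s)$ be the minimum and the maximum of $P_AF$ on $\T_{m,s}$. By (\ref{r:add}) and $\Delta_m\leq0$, we have $a(s)+\psi(s)\leq b(s')+\psi(s')$. A suitable translate gives
\[
b(s')-a(s)\geq2\kappa\,|\sin\pi(s-s')|.
\]
We exchange $s$ and $s'$, and add the two inequalities.
\end{proof}

Let $F\in\cV$ and let $A$ be generic in $\cA_m$. By (\ref{r:osc}), $P_AF$ is laminar on all the fibres of $m$ with at most one exception. A circle with a point removed is connected, so by Lemma \ref{l:laminar} the subtorus $H'$ is the same for all of them. Its tangent space is $M^\perp$ for a two-dimensional subspace $M=M(F,A)\subset\Q^N$ containing $m$.

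We say that a fibre is \emph{good} for $A$ if $\osc P_AF\geq\kappa$ on it. By (\ref{r:osc}), at least two of the three fibres with $s=0,1/3,2/3$ are good. Lemmas \ref{l:near} and \ref{l:laminar} immediately give the following.

\begin{lemma}\label{l:test}
Let $F\in\cV$, $A_0\in\cA_m$ and $G=P_{A_0}F$. Let $A$ be generic in $\cA_m$ and sufficiently close to $A_0$. Then $P_AG$ is not constant on any fibre which is good for $A$. If $P_AG$ is constant along a line of direction $v$ in such a fibre, then $v\perp M(F,A)$.
\end{lemma}

\begin{lemma}\label{l:constant}
If $\cA_m\neq\emptyset$, then $M(F,A)$ is the same for all $F\in\cV$ and all generic $A\in\cA_m$. We denote it by $M(m)$.
\end{lemma}

\begin{proof}
For a fixed $A$, the plane $M(F,A)$ is locally constant in $F$ by Lemma \ref{l:laminar}, thus constant on $\cV$. We now fix $F$.

Call $A_0\in\cA_m$ \emph{tame} if $R(A_0)=\Q m$ and $\dim R(v)\leq3$ for all non-zero $v\in\Pi_{A_0}$. If $A_0$ is not tame, then either $nA_0=0$ for a rational $n\notin\Q m$, or there are rational $n_1,n_2,n_3$, independent modulo $m$, such that the $3\times2$ matrix with the rows $n_iA_0$ has rank at most one. These conditions define countably many algebraic sets of codimension two in the convex set $\cA_m$. The cone over such a set from a given point has measure zero. Hence any two generic points of $\cA_m$ can be joined by a broken line consisting of tame points. As generic points are dense, it suffices to show that $M(F,A)=M(F,A')$ for generic $A,A'$ close to a tame $A_0$.

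Choose a fibre which is good for both $A$ and $A'$. By Theorem \ref{t:limit}, on this fibre $G=P_{A_0}F$ is invariant under a subtorus of codimension two in the fibre. Thus $G=g\circ\pi$ there, where $\pi$ is the quotient map to $\T^2$. As $A$ is generic, $B=d\pi\circ A$ is invertible, and on the fibre $P_AG=(P_Bg)\circ\pi$.

The function $P_Bg$ is not constant by Lemma \ref{l:test}. By Theorem \ref{t:limit}, it is a function of $n\cdot y$, $y\in\T^2$, for a primitive $n\in\Z^2$. Lemma \ref{l:test} then shows that $M(F,A)^\perp$ is the kernel of $v\mapsto n\cdot d\pi(v)$ on $m^\perp$. Furthermore, by Proposition \ref{p:first} for $N=2$, there is a level $h$ such that $n\cdot y$ varies by a uniformly bounded amount on the connected subsets of $\{g\leq h\}$ and of $\{g\geq h\}$ in $\R^2$.

In the same way $A'$ gives $n'$ and $h'$, and we may assume that $h'\leq h$. Suppose $n$ and $n'$ are independent, and consider a large square in the coordinates $n\cdot y$, $n'\cdot y$. The set $\{g\leq h\}$ does not cross it in the direction of the first coordinate. By duality, a path in $\{g>h\}\subset\{g\geq h'\}$ crosses it in the direction of the second one, which is impossible. Thus $n'=\pm n$, and $M(F,A)=M(F,A')$.
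\end{proof}

\begin{lemma}\label{l:meet}
If $m_1,m_2$ are independent and $\cA_{m_1}\cap\cA_{m_2}\neq\emptyset$, then $M(m_1)\cap M(m_2)\neq0$.
\end{lemma}

\begin{proof}
Assume the contrary, and fix $F\in\cV$. Choose a simple $A_0\in\cA$ with $R(A_0)=\Q m_1+\Q m_2$, and let $G=P_{A_0}F$. Let $H$ be the subtorus tangent to $\{m_1,m_2\}^\perp$, so that $G$ is constant or laminar on each coset of $H$. For $i=1,2$, choose a generic $A_i\in\cA_{m_i}$ close to $A_0$, and a fibre $X_i$ of $m_i$ which is good for $A_i$.

Suppose that $G$ is constant on a coset of $H$ in $X_1$. Let $G^-(z)$ and $G^+(z)$ be the minimum and the maximum of $G$ on $z+H$. On each leaf of $A_1$, these are functions of the single linear variable $m_2\cdot z$. Hence $G^-\leq P_{A_1}G\leq G^+$, and $P_{A_1}G$ is constant on the same coset. By Lemma \ref{l:test}, $M(m_1)$ is orthogonal to $H$, so it contains $m_2$. This contradicts our assumption. The same applies to $X_2$.

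Thus $G$ is laminar on each coset of $H$ in $X_1\cup X_2$. This set is connected, as $m_1,m_2$ are independent. By Lemma \ref{l:laminar}, on $X_1\cup X_2$ the function $G$ is invariant under one subtorus $H'$ of dimension $N-3$. Then so is $P_{A_i}G$ on $X_i$, and by Lemma \ref{l:test} both $M(m_i)$ are orthogonal to $H'$. Two planes in a three-dimensional space have a common line, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:second}]
As $N\geq4$, there are five pairwise independent real vectors orthogonal to $\Pi_{A_*}$. Choose narrow open cones $\mathcal C_1,\dots,\mathcal C_5\subset\R^N$ around them, such that for $i\neq j$ any $m_i\in\mathcal C_i$ and $m_j\in\mathcal C_j$ are independent, and the orthogonal projection of $A_*$ to $\{m_i,m_j\}^\perp$ lies in $\cA$. Lemma \ref{l:meet} then applies to all such pairs of primitive vectors.

Fix linearly independent primitive vectors $m_i\in\mathcal C_i$, $i=1,\dots,4$. Two-dimensional subspaces which pairwise intersect non-trivially either have a common line, or lie in one three-dimensional space. The latter is impossible for $M(m_1),\dots,M(m_4)$, so they have exactly one common line $\Q n$. Applying the same fact to five subspaces, we get
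\begin{equation}\label{r:common}
n\in M(m)\qquad\text{for every primitive } m\in\mathcal C_5 .
\end{equation}

Choose a cylindrical $A\in\cA$ whose first column is a multiple of a primitive $e\in\Z^N$ with $n\cdot e\neq0$. We take it so close to $A_*$ that some $\mu\in\mathcal C_5$ is orthogonal to $\Pi_A$. We claim that $G=P_AF$ is constant for all $F\in\cV$.

Assume it is not. The leaves of $A$ are dense, so $G$ is constant in one direction $v\in\Pi_A$ on the whole torus. If $v$ is not parallel to $e$, then $R(v)\cap e^\perp=R(A)=0$, so $\dim R(v)\leq1$. Then $G$ is a non-constant function of some $m\cdot z$, and $\Delta_m(F,A)>0$, which is excluded. Thus $G$ is constant in the direction $e$.

Choose primitive $m^j\in\mathcal C_5\cap e^\perp$ whose directions converge to that of $\mu$. As $R(A)=0$, we have $|m^j|\to\infty$. Changing only the second column of $A$, we find $A^j\to A$ with $R(A^j)=\Q m^j$. Fix $h$ and $\ve>0$ such that the open sets $\{G>h+\ve\}$ and $\{G<h-\ve\}$ are non-empty, and $t$ such that $\|S_t^AF-G\|<\ve$. We now fix $j$ so large that $A^j\in\cA$, that $\|S_t^{A^j}F-G\|<\ve$, and that every fibre of $m^j$ meets both of these open sets.

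Every leaf of $A^j$ is dense in a fibre of $m^j$. It therefore contains a line of direction $e$ on which $S_t^{A^j}F>h$, and another one on which $S_t^{A^j}F<h$. These lines are closed in $\T^N$. By comparison with functions of one linear variable, both inequalities hold also for $P_{A^j}F$. Hence, on each leaf, the direction given by Theorem \ref{t:limit} is that of $e$.

We apply Lemma \ref{l:test} with $A_0=A^j$ and $m=m^j$. The function $P_{A^j}F$ is constant in the direction $e$ on $\T^N$, and so is its image under any $P_{A'}$. Thus $e\perp M(m^j)$. This contradicts (\ref{r:common}), as $n\cdot e\neq0$.
\end{proof}

\section{Cylindrical directions}\label{s:period}

We now prove Proposition \ref{p:third}. Let $\Pi_A$ be spanned by a primitive $e\in\Z^N$ and by $w\in\R^N$. Assume, contrary to the claim, that $P_AF$ is a constant $c(F)$ for all $F$ in a non-empty open set $\cV\subset C^\infty(\T^N)$. Note that $|c(F)-c(F')|\leq\|F-F'\|$. We will minimize the number of arcs of the level $c(F)$ which cross a finite part of a leaf, and then lower this number by a perturbation.

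Let $C_T=\R/\Z\times[0,T]$. For a triple $(F,z,T)$ we write in this section
\[
f(x,y)=F(z+xe+yw),\qquad (x,y)\in C_T,
\]
and use the same letter for the lift of $f$ to the strip $\R\times[0,T]$. As $\Pi_A$ is not rational, the map $(x,y)\mapsto z+xe+yw$ embeds $C_T$ in $\T^N$. We call its image the \emph{cylinder} of $(z,T)$.

A level $h$ is \emph{regular} for $(F,z,T)$ if it is a regular value of $f$ and of its restrictions to the two boundary circles. In that case, let $\nu(F,z,T,h)$ be the number of \emph{crossing arcs}, i.e.\ of the arcs of $\{f=h\}$ which join the two boundary circles. If one cylinder is a part of another one, then each crossing arc of the longer contains a crossing arc of the shorter. Thus $\nu$ does not increase when the cylinder is extended.

\begin{lemma}\label{l:regular}
For each $T$, the level $c(F)$ is regular for a dense set of $(F,z)\in\cV\times\T^N$. Whenever it is regular, $\nu(F,z,T,c(F))>0$.
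\end{lemma}

\begin{proof}
Choose $z'$ close to $z$ so that the cylinders of $(z,T)$ and $(z',T)$ are disjoint. After a small perturbation of $F$, each of them has only finitely many levels which are not regular. Adding a small function which is constant on one cylinder and vanishes on the other, we make these two finite sets disjoint. Then every level, in particular $c(F)$, is regular for one of the two cylinders.

If there is no crossing arc, then by duality $f\neq c(F)$ on a non-contractible loop. Its lift is unbounded, which contradicts Lemma \ref{l:bounded}.
\end{proof}

Let $\nu_*$ be the minimum of $\nu(F,z,T,c(F))$ over all the triples with $F\in\cV$ for which $c(F)$ is regular, and let it be attained at $(F_0,z_0,T_0)$. Denote by $\sigma_j$, $j\in\Z$, the consecutive lifts of the crossing arcs to the strip $\R\times[0,T_0]$. The other components of the level do not separate $\sigma_{j-1}$ from $\sigma_j$, so one component $\Omega_j$ of the complement of the level is adjacent to both. The sign of $f-c(F_0)$ on $\Omega_j$ alternates. Thus $\nu_*$ is even, and we may assume that the sign is positive for even $j$. Choose \emph{marked points} $q_j\in\Omega_j$ on the line $y=0$, with $q_{j+\nu_*}=q_j+(1,0)$.

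A regular level changes only by an isotopy under small perturbations. Hence, after shrinking $\cV$ around $F_0$, there are $\delta>0$ and a neighbourhood $O$ of $z_0$ such that this description holds, with the same marked points, for all $F\in\cV$, $z\in O$ and all the levels with $|h-c(F)|\leq\delta$. We call the cylinders of $(z,T_0)$, $z\in O$, \emph{gates}.

Let $T\geq T_0$. An \emph{even link} is a path in $\R\times[0,T]$ which joins two different marked points with even indices, and an \emph{odd link} is defined likewise. We set
\[
\alpha_T(F,z)=\sup_{\text{even links }\gamma}\ \min_\gamma f,\qquad \beta_T(F,z)=\inf_{\text{odd links }\gamma}\ \max_\gamma f .
\]
Both functions are continuous in $(F,z)$. The first one is non-decreasing in $T$, and the second one is non-increasing.

\begin{lemma}\label{l:links}
Let $F\in\cV$, $z\in O$ and $T\geq T_0$.

(i) Let $h$ be regular and $|h-c(F)|\leq\delta$. Then $\nu(F,z,T,h)<\nu_*$ if and only if $\alpha_T(F,z)>h$ or $\beta_T(F,z)<h$.

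(ii) We have $\alpha_T(F,z)\leq c(F)\leq\beta_T(F,z)$.
\end{lemma}

\begin{proof}
(i) Follow the level line which begins with $\sigma_j$ until it reaches the boundary of $\R\times[0,T]$. Every crossing arc is obtained in this way. If all these lines reach $y=T$, then $\nu=\nu_*$, and they separate the marked points from each other. Thus every link meets $\{f=h\}$.

Otherwise $\nu<\nu_*$, and a line which begins with some $\sigma_j$ returns to $y=0$ along some $\sigma_i$, $i\neq j$. Paths running along its two sides join $\Omega_j$ and $\Omega_{j+1}$ to those of $\Omega_i,\Omega_{i+1}$ which have the same sign. As $\{i,i+1\}\neq\{j,j+1\}$, we obtain an even link in $\{f>h\}$ or an odd link in $\{f<h\}$.

(ii) If one of the inequalities failed, it would fail in a neighbourhood of $(F,z)$. By Lemma \ref{l:regular}, it would then fail at a point where $c(F)$ is regular. By (i), this contradicts the minimality of $\nu_*$.
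\end{proof}

\begin{lemma}\label{l:equal}
For every $F\in\cV$ there are $z\in O$ and $T\geq T_0$ such that
\[
\alpha_T(F,z)=c(F)=\beta_T(F,z),
\]
and such that $c(F)$ is a regular value of $f$ on both boundary circles of $C_T$.
\end{lemma}

\begin{proof}
Let $c=c(F)$, and let $O'$ be a non-empty open set with the closure in $O$. As $R(A)=0$, the linear flow of $w$ on the quotient of $\T^N$ by the circle $\R e$ is minimal. Hence a leaf contains an infinite sequence of consecutive disjoint gates with base points $z_i\in O'$ and with bounded gaps. Let the cylinder of $(z_i,T_i)$ extend from the beginning of the $i$-th gate to the end of the next one, and let $\bar T=\sup T_i<\infty$.

By Sard's theorem, almost every $h\in(c-\delta,c)$ is regular for all these cylinders. Each crossing arc of the $i$-th cylinder contains a crossing arc of the $(i+1)$-st gate. If all the cylinders had $\nu=\nu_*$, the latter arc would be the beginning of a crossing arc of the $(i+1)$-st cylinder. Continuing, we would obtain an unbounded level line, contrary to Lemma \ref{l:bounded}. So $\nu<\nu_*$ for some $i$, and both parts of Lemma \ref{l:links} together give $\alpha_{\bar T}(F,z_i)>h$. Letting $h\to c$, we find $z^+\in O$ with $\alpha_{\bar T}(F,z^+)=c$. In the same way we find $z^-\in O$ with $\beta_{\bar T}(F,z^-)=c$.

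The cylinders of $(z^+,\bar T)$ and $(z^-,\bar T)$ intersect. Otherwise we could slightly raise $F$ on the first one and keep it on the second one. We would get $F'\in\cV$ with $\alpha_{\bar T}(F',z^+)>\beta_{\bar T}(F',z^-)$, contrary to Lemma \ref{l:links}, (ii).

Thus both are parts of the cylinder of $(z,T)$, where $z$ is one of $z^\pm$ and $T\geq2\bar T$. We choose $T$ so that this cylinder also ends with a gate, which gives the claim about the boundary circles. For almost every $h\in(c-\delta,c)$ we have
\[
\nu(F,z,T,h)\leq\nu(F,z^+,\bar T,h)<\nu_*,
\]
so $\alpha_T(F,z)=c$ by Lemma \ref{l:links}. Similarly, $\beta_T(F,z)=c$.
\end{proof}

We now choose $F$. Consider the multijets of order two at $j$ distinct points which lie on one leaf, have equal values, and have zero derivative along the leaf. They form a countable union of submanifolds of codimension
\[
(j-1)(N-2)+(j-1)+2j=jN+j-(N-1).
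\]
If in addition one of the Hessians along the leaf is degenerate, the codimension increases by at least one. By the multijet transversality theorem \cite[Theorem II.4.13]{GG}, a residual set of functions avoids all those submanifolds whose codimension exceeds $jN$. We can thus fix $F\in\cV$ with the following property: on any leaf, at most $N-1$ critical points of the restriction of $F$ have the same value, and if $N-1$ do, they are all non-degenerate.

Let $z,T$ be given by Lemma \ref{l:equal}, let $c=c(F)$, and let $K$ be the set of critical points of $f$ in $C_T$ with the value $c$. We call a compact set $Y\subset C_T$ a \emph{positive bridge} if $f\geq c$ on $Y$, and every neighbourhood of $Y$ contains the projection of an even link. A \emph{negative bridge} is defined with $f\leq c$ and odd links.

\begin{lemma}\label{l:bridge}
There is a positive or a negative bridge which contains at most $N-2$ points of $K$.
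\end{lemma}

\begin{proof}
As $\alpha_T=c$, the set $\{f\geq c\}$ is a positive bridge. We may thus assume that $K$ consists of $N-1$ non-degenerate points. We work in the strip $\R\times[0,T]$.

For small $\ve>0$ the level $c+\ve$ is regular and exceeds $\beta_T$. As in the proof of Lemma \ref{l:links}, one of its arcs joins two different arcs $\sigma_i,\sigma_j$. There is no even link in $\{f>c+\ve\}$, so $\{i,j\}=\{l-1,l\}$ for an even $l$. Let $L$ be the component of $\{f>c\}$ which contains $q_l$. As $\ve\to0$, the arc converges to a path $\Gamma\subset\overline L\cap\{f=c\}$, which passes only through regular points and saddles. Prolonging $\Gamma$ within $\Omega_{l-1}$ and $\Omega_{l+1}$, we obtain an odd link in $\{f\leq c\}$, and its projection is a negative bridge. If it misses a point of $K$, we are done.

Otherwise, every critical point of the level $c$ in the strip is a saddle, and one of its two positive sectors lies in an integer translate of $L$. Each such translate contains an even marked point.

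For small $\ve>0$ the set $\{f\geq c-\ve\}$ retracts to $\{f\geq c\}$, which therefore contains an even link. So there is a chain $L_0,\dots,L_r$ of components of $\{f>c\}$, with consecutive members touching at a saddle, such that $L_0$ and $L_r$ contain two different even marked points. In a shortest such chain, $L_1,\dots,L_{r-1}$ contain no marked points. But of any two consecutive members, one is a translate of $L$. Hence $r\leq2$, and there is an even link on which $f>c$ except at two points or fewer. Its projection is the required bridge, as $2\leq N-2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:third}]
Let $Y$ be given by Lemma \ref{l:bridge}. The two cases are symmetric, so assume that it is a positive bridge. The differentials of $F$ at the points of $Y\cap K$ are at most $N-2$ linear forms on the $(N-2)$-dimensional space $\R^N/\Pi_A$. Hence there is a vector $\eta\notin\Pi_A$ on which they are all non-negative.

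Choose $\psi\in C^\infty(\T^N)$ with $\psi=0$ and $\partial_\eta\psi=1$ on the cylinder of $(z,T)$. Let $F'=F+\ve\psi$, with $\ve>0$ so small that $F'\in\cV$. As $F'=F$ on the cylinder, Lemma \ref{l:links}, (ii) gives
\begin{equation}\label{r:upper}
c(F')\leq\beta_T(F',z)=c .
\end{equation}

Let $f_\tau$ be the function on $C_T$ associated to $(F',z+\tau\eta,T)$. Then $f_\tau=f+\tau g+O(\tau^2)$, where $g>0$ on $Y\cap K$. Consider the vector field
\[
X=(\partial_xf)\,\partial_x+y(T-y)(\partial_yf)\,\partial_y .
\]
It is tangent to the boundary of $C_T$, and $Xf\geq0$. As $c$ is a regular value on the boundary circles, $Xf>0$ on $\{f=c\}\setminus K$. By compactness, there is $\lambda>0$ such that $g+\lambda Xf>0$ on $Y\cap\{f=c\}$. If $\Phi_\tau$ is the flow of $\lambda X$, then
\[
f_\tau\circ\Phi_\tau=f+\tau(g+\lambda Xf)+O(\tau^2).
\]
Thus for small $\tau>0$ we have $f_\tau\circ\Phi_\tau>c$ on $Y$, and so on the projection of some even link $\gamma$. The ends of $\Phi_\tau\circ\gamma$ are close to those of $\gamma$, and can be joined to them within $\{f_\tau>c\}$. Hence $\alpha_T(F',z+\tau\eta)>c$. As $z+\tau\eta\in O$, Lemma \ref{l:links}, (ii) gives $c(F')>c$, which contradicts (\ref{r:upper}).
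\end{proof}

\section{Proof of Corollary \ref{c:main}}\label{s:last}

Let $\mathcal Z$ be the open and dense set from Theorem \ref{t:main}. For each non-empty $B$ in a countable base of $G_{N,2}$, the projection of $\mathcal Z\cap(C^\infty(\T^N)\times B)$ to $C^\infty(\T^N)$ is open and dense. The intersection of these projections is the set required in (i).

Evaluation of a smooth family at a fixed $\lambda\in\Lambda$ is a continuous open map, so the preimage of $\mathcal Z$ under it is open and dense. Intersecting these preimages over a countable dense set of $\lambda$ gives (ii).

To prove (iii), choose affine coordinates $(x,y)$ on a plane parallel to $\Pi$, with $y=m\cdot z$. Neither $\{F\leq h\}$ nor $\{F\geq h\}$ crosses the rectangle $[-r,r]\times[0,2W]$ vertically. By duality, both $\{F>h\}$ and $\{F<h\}$ cross it horizontally. Every path crossing it vertically thus meets $\{F=h\}$, and by duality again a level line crosses it horizontally. As the level is non-singular, only finitely many of its lines meet $\{0\}\times[0,2W]$. One of them crosses the rectangles for all $r$, and so passes through its strip.

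Finally, the Hamiltonian flow of $F$ along the planes parallel to $\Pi$ preserves the Haar measure on $\T^N$. A non-singular unbounded level line which does not pass through its strip is a trajectory on which $x(t)$ tends to the same infinite limit as $t\to\pm\infty$, say to $+\infty$. On the union of such trajectories in $\T^N$, the function $x(0)-\inf_tx(t)$ is well defined, finite and measurable. It tends to infinity along each of them. By the Poincar\'e recurrence theorem, this union has measure zero.

\section{Discussion}

The proof is by contradiction, and gives no estimate of the size of the zone found near a given pair, of its class $m$, or of the width $W$. In particular, it says nothing about the measure of the set of chaotic directions. Nor does it conflict with the observation in \cite{DMN} that, for large $N$, regular level lines may look chaotic on finite scales.

We perturbed the function $F$, and not only the direction, both in Lemma \ref{l:osc} and in Section \ref{s:period}. For this reason we obtain a residual set of functions in Corollary \ref{c:main}, (i). We do not know whether for $N\geq5$ it contains an open and dense set, as it does for $N\leq 4$. It would also be interesting to decide whether the zones are dense for specific potentials, such as $F=\sum_{j}\cos2\pi z_j$. Theorem \ref{t:limit} and Proposition \ref{p:first} hold for every continuous $F$, so they remain available in that setting.

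\end{document}
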